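# Optimal convergence rates for vanishing viscosity and for Glimm's scheme in hyperbolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $L^1$ convergence rate of the vanishing viscosity limit for one-dimensional strictly hyperbolic systems with small BV data. The rate is $\sqrt\varepsilon$, with no logarithm, if each field is genuinely nonlinear or linearly degenerate. For arbitrary strictly hyperbolic systems it is $\varepsilon^{1/3}$. Both exponents are optimal. We also prove the optimal rate $\sqrt\varepsilon$ for Glimm's scheme with random sampling. The starting point for this last result is Colombo and Guerra's construction of the stability functional.

## 1. Results

Let $A(u)$ be a smooth matrix with real distinct eigenvalues near a compact set $\mathcal K\subset\mathbb R^n$. Consider
$$u_t+A(u)u_x=\varepsilon u_{xx},\qquad u(0)=\bar u,\qquad \bar u(-\infty)\in\mathcal K. \tag{1}$$
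If $\mathrm{TV}(\bar u)$ is small, Bianchini and Bressan [BB] proved that the solutions $u^\varepsilon(t)$ converge as $\varepsilon\to0$ to a semigroup trajectory $S_t\bar u$. We write (H) for Lax's hypothesis that each field is genuinely nonlinear or linearly degenerate.

**Known rates.** For scalar equations, Kuznetsov [K] proved the error bound $C\sqrt{\varepsilon t}$. For systems with general small BV data, the best results I know are these.

- If all fields are genuinely nonlinear, Bressan and Yang [BY] proved the bound $C(1+t)\sqrt\varepsilon\,|\ln\varepsilon|$.
- With linearly degenerate fields, as in the full Euler system, Bressan, Huang, Wang and Yang [BHWY] obtained the exponent $1/4$ (I quote this from memory).
- Without (H), I know of no rate.

**Theorem 1.** There are $\delta,C>0$ such that, if $\mathrm{TV}(\bar u)\le\delta$, then for all $\varepsilon,t>0$:

(a) under (H), $\ \|u^\varepsilon(t)-S_t\bar u\|_{L^1}\le C\sqrt{\varepsilon t}$;

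(b) in general, $\ \|u^\varepsilon(t)-S_t\bar u\|_{L^1}\le C(\sqrt{\varepsilon t}+\varepsilon^{1/3}t^{2/3})$.

The system need not be conservative. Part (a) is optimal already for a linear equation with step data. Part (b) is optimal as a bound uniform in the data.

**Theorem 2.** There is a $4\times4$ system of conservation laws with polynomial flux, strictly hyperbolic near $0$, with the following property. For every small $\delta>0$ there are $c_0>0$, $\varepsilon_n\to0$ and data $\bar u_n$, with total variation and supremum norm at most $4\delta$, such that
$$\|u^{\varepsilon_n}(1)-S_1\bar u_n\|_{L^1}\ge c_0\,\varepsilon_n^{1/3}.$$

For Glimm's scheme [G], let $A=Df$ satisfy (H) near $0$. Normalize the coordinates so that all speeds lie in $(0,1)$. Put $I_j=[j\varepsilon,(j+1)\varepsilon)$ and $(R_\vartheta u)(x)=u((j+\vartheta)\varepsilon)$ for $x\in I_j$. The scheme is
$$u^{k+1}=R_{\vartheta_k}S_\varepsilon u^k,$$
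where the $\vartheta_k$ are independent and uniform in $[0,1)$.

Lucier [L] proved the expected error $O(\sqrt\varepsilon)$ for scalar equations. For systems, the known rate is $o(\sqrt\varepsilon|\ln\varepsilon|)$. It requires a low-discrepancy sequence in place of the random one (Bressan–Marson [BM], extended beyond (H) in [AM, MB]).

**Theorem 3.** Let $u^0$ be compactly supported and constant on each $I_j$, with $V_0=\mathrm{TV}(u^0)$ small. For $t=N\varepsilon$ and $\gamma\ge0$,
$$\mathbb P\Big(\max_{k\le N}\|u^k-S_{k\varepsilon}u^0\|_{L^1}>C(1+\gamma)V_0\sqrt{\varepsilon t}\Big)\le e^{-\gamma^2/2}.$$

In particular, the expected error is $O(\sqrt{\varepsilon t})$. This is optimal, because an isolated shock performs a random walk.

**The methods.** Colombo and Guerra [CG] defined the Bressan–Liu–Yang functional [BLY] on all small BV functions, independently of any approximation scheme. Their key observation is that its weights depend only on the order of the waves and decrease when values are deleted. We average their functional over translations of size $h$, as Kuznetsov and Lucier did with the $L^1$ norm. A centred displacement of the waves then costs only its variance divided by $h$. This proves Theorem 3.

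Infinitesimally, the averaged functional assigns the cost $\int|v|(h+\xi^2/h)\,dx$ to a displacement $\xi$ of a wave density $v$. We prove Theorem 1 by representing a change of viscosity as such a displacement and estimating this cost. That proof resembles the proof of Theorem 3 in this respect, but its technical input comes from [BB]. Describing perturbations by wave shifts goes back to Bressan [B].

## 2. Proof of Theorem 3

We recall what is needed from [CG]. Functions are right continuous and have small total variation. Let $\mu_j$ be the wave measures of $u$ and $Q(u)$ its Glimm potential. Set
$$B_i[u](q,x)=\sum_{j<i}|\mu_j|((x,\infty))+\sum_{j>i}|\mu_j|((-\infty,x])+\kappa_2Q(u).$$
For a genuinely nonlinear field, add $|\mu_i|((x,\infty))$ if $q\ge0$ and $|\mu_i|((-\infty,x])$ if $q<0$. Let $q_1,\dots,q_n$ be the parameters of the Hugoniot curves joining $u(x)$ to $v(y)$, and put
$$\Phi(u,x;v,y)=\sum_i|q_i|\big(1+\kappa_1B_i[u](q_i,x)+\kappa_1B_i[v](-q_i,y)\big).$$
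For suitable constants $\kappa_1,\kappa_2$ the following hold.

- [CG, Theorem 1.1] The functional $\Xi(u,v)=\int\Phi(u,x;v,x)\,dx$ is equivalent to $\|u-v\|_{L^1}$ and nonincreasing along $S$.
- [CG, Lemma 3.8] If $u$ is piecewise constant and $\check u=\sum_\alpha u(y_\alpha)\mathbf 1_{[x_\alpha,x_{\alpha+1})}$ is a finite sum with $y_\alpha\in[x_\alpha,x_{\alpha+1})$, then $B_i[\check u](q,x)\le B_i[u](q,x)+C|\check u(x)-u(x)|$.
- [CG, Lemma 4.2] Every $u$ is a uniform limit of piecewise constant functions for which $Q$, and $|\mu_j|$ of every interval, converge.

Apply the second fact at $x=y_\alpha$, where the error term vanishes. The third fact extends the result to every compactly supported $u$. Since $B_i[R_\vartheta u](q,\cdot)$ is constant on each cell,
$$\Phi(R_\vartheta u,x;v,y)\le\Phi(u,(j+\vartheta)\varepsilon;v,y)\qquad(x\in I_j). \tag{2}$$

Let $\varrho_h\ge0$ be an even mollifier of width $h=\varepsilon\sqrt N$, and define
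$$\Xi_h(u,v)=\int\varrho_h(y)\,\Xi(u,v(\cdot+y))\,dy=\iint\varrho_h(x-y)\Phi(u,x;v,y)\,dx\,dy .$$
Since $S$ commutes with translations, $\Xi_h$ is nonincreasing along $S$. Let $X_k=\Xi_h(u^k,S_{k\varepsilon}u^0)$. By Glimm's estimates, all total variations involved are at most $CV_0$. Hence
$$X_0\le ChV_0,\qquad \|u^k-S_{k\varepsilon}u^0\|_{L^1}\le CX_k+ChV_0 .$$

Write $F(x,y)=\Phi(S_\varepsilon u^k,x;S_{(k+1)\varepsilon}u^0,y)$. By (2),
$$X_{k+1}-X_k\le Y_k:=\sum_j\int_{I_j}\!\int\varrho_h(x-y)\big(F((j+\vartheta_k)\varepsilon,y)-F(x,y)\big)\,dy\,dx .$$
The oscillation of $F(\cdot,y)$ on $I_j$ is at most $C\,\mathrm{TV}(S_\varepsilon u^k;I_j)$. Here the jump of the weights at $q_i=0$ is harmless, because they are multiplied by $|q_i|$. Thus $|Y_k|\le C\varepsilon V_0$.

After symmetrization, the conditional mean of $Y_k$ given the past is
$$\frac1{2\varepsilon}\sum_j\iint_{I_j^2}\!\int\big(\varrho_h(x-y)-\varrho_h(x'-y)\big)\big(F(x',y)-F(x,y)\big)\,dy\,dx\,dx'\le\frac{C\varepsilon^2V_0}{h}.$$
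These means add up to at most $ChV_0$. By the maximal Azuma–Hoeffding inequality, the centred partial sums all stay below $C\gamma hV_0$ with probability at least $1-e^{-\gamma^2/2}$. Since $h=\sqrt{\varepsilon t}$, the theorem follows. ∎

## 3. Viscous waves

### 3.1 Reduction to a linear estimate

Let $u$ solve (1) with $\varepsilon=1$ and smooth data whose derivatives are all integrable. Define
$$\mathcal Lz=z_t+A(u)z_x+(DA(u)\cdot z)u_x-z_{xx},$$
and let $z$ solve $\mathcal Lz=u_{xx}$ with $z(0)=0$. We shall prove
$$\|z(T)\|_{L^1}\le C\sqrt T\ \text{ under (H)},\qquad \|z(T)\|_{L^1}\le C(\sqrt T+T^{2/3})\ \text{ in general}, \tag{3}$$
with $C$ independent of the data.

This implies Theorem 1. For mollified data, differentiate (1) in $\varepsilon$ and rescale. This gives $\partial_\varepsilon u^\varepsilon(t,x)=\varepsilon^{-1}z(t/\varepsilon,x/\varepsilon)$, where $z$ corresponds to the data $\bar u(\varepsilon\,\cdot)$. Hence $\|\partial_\varepsilon u^\varepsilon(t)\|_{L^1}=\|z(t/\varepsilon)\|_{L^1}$. Integrate in the viscosity from $0$ to $\varepsilon$. Then remove the mollification using the uniform $L^1$ stability in [BB, Theorem 1].

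### 3.2 Facts from Bianchini–Bressan

Fix a small $\delta_1$, then $\delta_0\ll\delta_1$, and take $\mathrm{TV}(\bar u)\ll\delta_0$. Constants $C$ may depend on $\delta_0$. Constants $C_0$ do not. Let $\lambda_i,r_i$ be the eigenvalues and unit eigenvectors of $A$, and let $\lambda_i^*=\lambda_i(\bar u(-\infty))$.

**(B1)** [BB, §§2, 11] Solutions of $\mathcal Lz=0$ satisfy $\|z(t)\|_{L^1}\le C\|z(t')\|_{L^1}$ for $t\ge t'$. Also $\|u_{xx}(t)\|_{L^1}\le Ct^{-1/2}$ up to a fixed time $\hat t\approx\delta_0^{-2}$.

**(B2)** [BB, §4] There are unit vectors $\tilde r_i(u,v,\sigma)$, with as many derivatives as needed, such that $\tilde r_i(u,0,\sigma)=r_i(u)$. With $\tilde\lambda_i=\langle\tilde r_i,A\tilde r_i\rangle$,
$$(A-\tilde\lambda_i)\tilde r_i=v\big(\tilde r_{i,u}\tilde r_i+(\tilde\lambda_i-\sigma)\tilde r_{i,v}\big).$$

**(B3)** [BB, §5] For $t\ge\hat t$,
$$u_x=\sum_iv_i\tilde r_i,\qquad u_t=\sum_i(w_i-\lambda_i^*v_i)\tilde r_i,\qquad\sigma_i=\lambda_i^*-\theta(w_i/v_i),$$
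where $\tilde r_i=\tilde r_i(u,v_i,\sigma_i)$. The smooth odd function $\theta$ is the identity on $[-\delta_1,\delta_1]$, vanishes outside $[-3\delta_1,3\delta_1]$, and satisfies $|\theta(\rho)|\le|\rho|$. The components $v_i,w_i$ are $C^{1,1}$ functions of $(u,u_x,u_t)$. They and their first $x$-derivatives are bounded by $C_0\delta_0$ in $L^1\cap L^\infty$. Moreover $|\tilde\lambda_i-\lambda_i^*|\le C_0\delta_0$.

By (B1), (3) holds for $T\le\hat t$, so let $T>\hat t\ge1$. From now on $\iint$ means integration over $[\hat t,T]\times\mathbb R$. We write $g\in\mathcal R$ if $\iint|g|\le C$ uniformly in $T$ and in the data.

**(B4)** [BB, §§6–10] Put $\mathcal M_ig=g_t+(\tilde\lambda_ig)_x-g_{xx}$. The following belong to $\mathcal R$:
$$\phi_i=\mathcal M_iv_i,\qquad\psi_i=\mathcal M_iw_i,\qquad v_iw_{i,x}-w_iv_{i,x},\qquad |v_i|\,\big|(w_i/v_i)_x\big|^2\,\mathbf 1_{|w_i/v_i|\le3\delta_1}.$$
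The last two are the dissipations of the area and length functionals.

**(B5)** [BB, §7] For $i\ne j$, we have $v_i(t,x)v_j(t,x+d)\in\mathcal R$, uniformly in $d$. The transversal interaction lemma applies to any two scalar drift-diffusion equations whose drifts have separated ranges, so it covers the translates.

### 3.3 Each family almost solves the linearized equation

Fix a family and drop its index. Write $\lambda=\tilde\lambda_i$ and
$$V=v\tilde r,\qquad V^\perp=u_x-V,\qquad\rho=w/v,\qquad m=w-\theta(\rho)v,$$
$$e=v_x-(\lambda-\sigma)v,\qquad E=V_x-(A-\sigma)V.$$
We may assume $|\lambda-\lambda^*|,|\sigma-\lambda^*|\le1/24$. By (B2), $\tilde\lambda_\sigma=O(v)$ and $\tilde r_\sigma=vb$ with $b$ smooth. By (B3) and (B4), $v\sigma_x$ and $\lambda_x$ are bounded, and
$$v^2\sigma_x\in\mathcal R,\qquad |v|\sigma_x^2\in\mathcal R. \tag{4}$$

We set $\sigma=\lambda^*$ where $v=0$. Although $\sigma$ may be discontinuous where $v=w=0$, the functions $\sigma v$ and $\sigma|v|$ are Lipschitz and $V$ is $C^{1,1}$. Pointwise identities below hold almost everywhere.

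**Lemma 1.** $e,\ E,\ \mathcal LV\in\mathcal R$.

*Proof.* Differentiating $V$ and using (B2) gives
$$E=e(\tilde r+v\tilde r_v)+v^2\sigma_xb+v\tilde r_uV^\perp. \tag{5}$$
The last two terms are in $\mathcal R$. Also $\sum_iE_i=u_t+\sum_i\sigma_iV_i=\sum_im_i\tilde r_i$. The vectors $\tilde r_i+v_i\tilde r_{i,v}$ are uniformly independent, so
$$\iint|e_i-m_i|\le C+C_0\delta_0\sum_j\iint|m_j|. \tag{6}$$

Let $\zeta(\rho)$ be smooth and even, equal to $0$ for $|\rho|\le\delta_1/2$ and to $1$ for $|\rho|\ge\delta_1$. The function $v\,\mathrm{sgn}(w)\zeta^2$ is Lipschitz in $(v,w)$. Integrating its $x$-derivative gives
$$\int\mathrm{sgn}(w)\big(v_x\zeta^2+2v\zeta\zeta'\rho_x\big)\,dx=0.$$
Now $v_x=w+(\lambda-\lambda^*)v+(e-m)$. Where $\zeta\neq0$ we have $|v|\le2|w|/\delta_1$, hence $\mathrm{sgn}(w)v_x\ge|w|/2-|e-m|$. Young's inequality and (B4) give
$$\iint|m|\le2\iint|w|\zeta^2\le C+C_0\iint|e-m|.$$
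Together with (6), and since $\delta_0$ is small, this shows $m,e\in\mathcal R$. Then $E\in\mathcal R$ by (5).

Up to a term $O(|v||V^\perp|)\in\mathcal R$, the quantity $\mathcal LV$ equals $V_t+(\sigma V)_x-E_x$. Use (5) and the equation
$$v_t+(\sigma v)_x=\phi+e_x. \tag{7}$$
We obtain
$$\begin{aligned}V_t+(\sigma V)_x-E_x={}&\phi(\tilde r+v\tilde r_v)-e(\tilde r+v\tilde r_v)_x-v^2\sigma_x(\tilde r_v+b_x)\\&+v\tilde r_u(u_t+\sigma u_x)-(v\tilde r_uV^\perp)_x\\&+b\big(v^2(\sigma_t+\sigma\sigma_x)-(v^2\sigma_x)_x\big).\end{aligned}$$

The first line is in $\mathcal R$ by (4), since $(\tilde r+v\tilde r_v)_x$ is bounded and $|b_x|\le C(1+|\sigma_x|)$.

The second line is in $\mathcal R$ by (B5). Indeed,
$$u_t+\sigma u_x=\sum_jm_j\tilde r_j+\sum_{j\ne i}(\sigma-\sigma_j)V_j,$$
while $|v_x|\le|v|+|e|$ and $|V_{j,x}|\le C|v_j|+|E_j|$.

For the third line, the equations for $v$ and $w$ give
$$v^2(\sigma_t+\lambda\sigma_x)-(v^2\sigma_x)_x=-\theta'(v\psi-w\phi)+\theta''v^2\rho_x^2\in\mathcal R.$$
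By (4) we may replace $\lambda$ by $\sigma$ here. ∎

We also need a smoothed speed. Put
$$p=|v|,\qquad s(t,x)=\tfrac12\int_{x-1}^{x+1}\sigma(t,y)\,dy,\qquad\omega=|s-\sigma|+|s_x|+|\sigma_x| .$$

**Lemma 2.** $p\,\omega^2\in\mathcal R$.

*Proof.* Fix $t$. Let $J$ be an interval of length $3$ with middle third $J'$. Since $|p_x|\le p/12+|e|$, either $\int_J|e|\ge\frac14\sup_Jp$, or $\inf_Jp\ge\frac12\sup_Jp>0$.

In the first case, use that $|s-\sigma|+|s_x|$ is bounded. In the second, use that it is at most $C\int_J|\sigma_x|$ on $J'$. In both cases,
$$\int_{J'}p\,\omega^2\le C\int_J(|e|+p\sigma_x^2).$$
Sum over $J'$ and integrate in time. ∎

## 4. The displacement

Fix $h$ with $1\le h\le\sqrt T$. Thus $h\le\sqrt T\le T/h$. Put
$$\mathcal NF=F_t+(2s-\lambda)F_x-F_{xx},\qquad\beta(\xi)=2\exp(-h)\sinh\xi .$$
Define the displacement $\xi$ of the chosen family as the bounded solution of
$$\mathcal N\xi=\lambda-s-\beta(\xi),\qquad\xi(\hat t)=0. \tag{8}$$

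The maximum principle gives $|\xi|\le h+1$. The coefficients $\lambda,s$ and their $x$-derivatives are bounded. Local $W^{2,1}_q$ estimates for (8) and for its $x$-derivative therefore give
$$|\xi|+|\xi_x|+|\xi_{xx}|\le Ch. \tag{9}$$

A direct computation gives
$$\mathcal M(Fv)=F\phi+v\,\mathcal NF-2\big(v_x-(\lambda-s)v\big)F_x. \tag{10}$$
Kato's inequality gives $\mathcal Mp\le|\phi|$. So, for $F\ge0$,
$$\frac d{dt}\int pF\le\int|\phi|F+\int p\,\mathcal NF-2\int\big(p_x-(\lambda-s)p\big)F_x. \tag{11}$$
This also holds with $v_-=\max(-v,0)$ in place of $p$. The bracketed factors in (10) and (11) are bounded in absolute value by $|e|+p\omega$.

**Lemma 3.** We have
$$\iint p(1+\xi_x^2)\le CT,\qquad\iint\Big(p\beta'(\xi)+(|e|+p\omega)(1+|\xi_x|)\Big)\le CT/h.$$

*Proof.* Let $X=\iint p\xi_x^2$. By (9), Lemmas 1 and 2, and Cauchy–Schwarz,
$$Z:=\iint(|e|+p\omega)(1+|\xi_x|)\le Ch+C\sqrt{T+X}.$$
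Apply (11) to $F=\xi^2/2$, for which $\mathcal NF=\xi(\lambda-s-\beta)-\xi_x^2$. In the term $\int p\xi(\lambda-s)$, write $(\lambda-s)p=p_x+O(|e|+p\omega)$ and integrate by parts. This gives
$$X+\iint p\,\xi\beta\le Ch^2+C\sqrt{TX}+ChZ.$$
Hence $X+\iint p\xi\beta\le CT$ and $Z\le C\sqrt T$. Finally, $|\beta|\le\beta'\le(2\xi\beta+C)/h$. ∎

Substituting $V_x=(A-\sigma)V+E$ and (8), we find
$$\mathcal L(\xi V)-V_x=\xi\,\mathcal LV-(1+2\xi_x)\big(E+(s-\sigma)V\big)-\beta V-(1+\xi_x)(A-\lambda)V.$$
By (9) and Lemmas 1 and 3, the first three terms have space-time $L^1$ norm at most $CT/h$. By (B2), $(A-\lambda)V=O(v^2)$.

Now $\sum_iV_{i,x}=u_{xx}$ and $\|\xi_iV_i\|_{L^1}\le Ch$. Duhamel's formula and (B1), applied to $z-\sum_i\xi_iV_i$, give
$$\|z(T)\|_{L^1}\le C\Big(\frac Th+\sum_iK_i\Big),\qquad K=\iint v^2|1+\xi_x|. \tag{12}$$

It remains to prove the following proposition. With $h=\sqrt T$ under (H), and $h=T^{1/3}$ otherwise, it gives (3).

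**Proposition 4.** We have $K\le CT/h$ in each of these cases:

1. the field is genuinely nonlinear;
2. the field is linearly degenerate;
3. the field is arbitrary and $h=T^{1/3}$.

## 5. Proof of Proposition 4

### 5.1 Genuinely nonlinear fields

Orient $r_i$ so that $\nabla\lambda_i\cdot r_i>0$. The chain rule, (4), (B5) and Lemma 1 give
$$v\lambda_x-\gamma v^2\in\mathcal R,\qquad\gamma:=\tilde\lambda_u\tilde r+(\lambda-\sigma)\tilde\lambda_v\ge\kappa>0. \tag{13}$$
The lower bound holds because $\delta_1$ and $\delta_0$ are small. Put $a=1+\xi_x$.

*Positive waves.* We have $\frac d{dt}\int v_+^2\le-\int\lambda_xv_+^2+2\int v_+|\phi|$. By (13), $\iint v_+^3\le C$. Cauchy–Schwarz and Lemma 3 then give $\iint v_+^2|a|\le C\sqrt T$.

*Negative waves.* Differentiating (8) gives
$$\mathcal Na=\lambda_xa+s_x(1-2a)-\beta'(\xi)(a-1).$$
For $F=\sqrt{a^2+\eta^2}$ with $0<\eta\le1$, it follows that
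$$\mathcal NF\le\lambda_xa^2/F+\omega(1+2|a|)+\beta'(\xi).$$
Use this in (11) with $v_-$ in place of $p$. The last integral in (11) becomes
$$\int O(|e|)F_x+\int(s-\sigma)v_-F_x=\int O(|e|)F_x-\int\big((s-\sigma)v_-\big)_xF.$$
Here $|F_x|\le Ch$ by (9), and $|((s-\sigma)v_-)_x|\le C(|e|+p\omega)$. Therefore (13) and Lemma 3 give
$$\kappa\iint v_-^2\,a^2/F\le CT/h.$$
Letting $\eta\to0$ proves case 1.

### 5.2 A two-point estimate

The next lemma localizes the area functional of [BB, §8]. Write $[g]=g(t,y)-g(t,x)$ and $\Pi=p(t,x)p(t,y)$, and set
$$I(g)=\iiint_{0<y-x<2h}|[g]|\,\Pi\;dx\,dy\,dt.$$

**Lemma 5.** We have
$$\iint v^2\le\frac{CT}h+\frac12I(\lambda),\qquad\iint v^2\big|\tfrac12+\xi_x\big|\le C\Big(\frac Th+I(\lambda)\Big),\qquad K\le C\Big(\frac Th+I(s)\Big).$$

*Proof.* For a function $D(t,x,y)$ put
$$\mathcal M^{(2)}D=D_t+(\lambda(x)D)_x+(\lambda(y)D)_y-D_{xx}-D_{yy}.$$
For a compactly supported Lipschitz weight $k=k(y-x)\ge0$ with $k''$ a measure, Kato's inequality gives
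$$\frac d{dt}\int_{\mathbb R^2}k|D|\le\int_{\mathbb R^2}k|\mathcal M^{(2)}D|+\int_{\mathbb R^2}\big(k'[\lambda]+2k''\big)|D|. \tag{14}$$

For the first bound, take $D=v(x)v(y)$ and $k(d)=(2h-|d|)_+^2/(4h)$. Then $k\le h$ and $|k'|\le1$. The measure $k''$ has an atom $-2$ at zero, and density at most $1/(2h)$ elsewhere. Integrating (14) in time gives the claim.

For the other bounds, put $Y=\xi+cx$, with $(c,g)=(\frac12,\lambda)$ or $(c,g)=(1,s)$. In both cases $\mathcal NY=cg-\beta$. By (10) and Lemma 3,
$$\mathcal M(Yv)=Y\phi+cgv+R,\qquad\iint|R|\le CT/h.$$
Take $D=[Y]v(x)v(y)$. Then
$$\mathcal M^{(2)}D=[Y]\big(\phi(x)v(y)+v(x)\phi(y)\big)+c[g]v(x)v(y)+R(y)v(x)-R(x)v(y).$$

Let $\chi$ be a smooth cutoff, equal to $1$ on $(-\infty,h]$ and to $0$ on $[2h,\infty)$, with $|\chi'|\le C/h$ and $|\chi''|\le C/h^2$. Use $k(d)=\chi(d)\min(1,d_+/\eta)$ in (14) and let $\eta\to0$. Since $D$ vanishes on the diagonal, the atoms of $2k''$ contribute $-2\int v^2|Y_x|\,dx$. On the support of $k$ we have $|[Y]|\le Ch$. Thus
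$$2\iint v^2|Y_x|\le CT/h+I(g)+\iiint\chi'[\lambda]\,|[Y]|\,\Pi .$$
The last term is at most $CI(\lambda)$. This proves the second bound.

For the third, split $[\lambda]=[s]+[\lambda-s]$. The first part contributes at most $CI(s)$. In the second, write $(\lambda-s)p=p_x+O(|e|+p\omega)$ and integrate by parts in the corresponding variable. The result is at most
$$C\iint(|e|+p\omega)+\frac Ch\iint p(1+|\xi_x|)\le CT/h.\qquad∎$$

### 5.3 Linearly degenerate fields

Here $\lambda=\lambda_i(u)+O(v)$ and $\partial_x\lambda_i(u)=O(v^2+\sum_{j\ne i}|v_j|)$. So for $x<y$,
$$|[\lambda]|\le C_0\Big(p(x)+p(y)+\int_{\mathbb R}v^2+\sum_{j\ne i}\int_x^y|v_j|\Big).$$
Using $\|v\|_{L^1}\le C_0\delta_0$, and (B5) for $0<d<2h$, we get
$$I(\lambda)\le C_0\delta_0\iint v^2+Ch.$$
Since $\delta_0$ is small, the first bound of Lemma 5 gives $\iint v^2+I(\lambda)\le CT/h$. The second bound then gives $K\le CT/h$. This proves case 2.

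### 5.4 Arbitrary fields

Let $h=T^{1/3}$ and $k(d)=h\tanh(d/h)$. Then $\int k'=2h$ and $|k''|\le2k'/h$. We claim that
$$\mathcal J:=\iiint k'(y-x)[\sigma]^2\,\Pi\le Ch. \tag{15}$$
Given (15), Cauchy–Schwarz and Lemma 2 yield
$$I(s)\le I(\sigma)+C\sqrt T\le C\sqrt{Th}=CT/h,$$
and Lemma 5 proves case 3.

*Step 1: a virial identity.* Put $\hat e=e\,\mathrm{sgn}\,v$. If $\Gamma\ge0$ is convex and positively homogeneous of degree one, Kato's inequality gives $\mathcal M\Gamma(v,w)\le C(|\phi|+|\psi|)$. Integrating shows that $\mathcal M\Gamma(v,w)$ is a measure of total variation at most $C$.

The function $|v|\theta(w/v)$ is homogeneous and smooth away from the origin. It becomes convex and nonnegative after adding $C\sqrt{v^2+w^2}$. Therefore $\mu=\mathcal Mp$ and $\nu=\mathcal M(\sigma p)$ have total variation at most $C$. Their definitions can be rewritten as
$$p_t+(\sigma p-\hat e)_x=\mu,\qquad(\sigma p)_t+(\sigma^2p-\sigma\hat e-p\sigma_x)_x=\nu. \tag{16}$$

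Differentiate $2\int_{\mathbb R^2}k(y-x)\,p(x)\,(\sigma p)(y)$, which is $O(h)$, and symmetrize in $x,y$. With $P=k'*p$ we obtain
$$\mathcal J\le Ch+2\iint Pp\,\sigma_x. \tag{17}$$
Note that $0\le P\le C$ and $\int P\,dx\le Ch$.

*Step 2: very small and very large densities.* Put $\eta=1/T$ and
$$H(p)=p\log\frac{p+\eta}{p+1/h},\qquad G=pH'-H=\frac{p^2}{p+\eta}-\frac{p^2}{p+1/h}.$$
Elementary estimates give
$$0\le pH''\le1,\qquad|H'|\le1+\log T\le Ch,\qquad H^2\le p/h,\qquad0\le p-G\le\sqrt{p\eta}+hp^2.$$
By (4) and Cauchy–Schwarz,
$$\iint P(p-G)|\sigma_x|\le C\sqrt{\eta hT}+Ch\le Ch. \tag{18}$$

*Step 3: the remaining densities.* Apply the chain rule to (7) with the $C^2$ function $H(|v|)-H'(0)|v|$. Add $H'(0)$ times the first equation of (16). The quadratic term satisfies
$$-H''v_xe=-H''e^2-(\lambda-\sigma)vH''e\le|e|.$$
Hence
$$H_t+(\sigma H-H'\hat e)_x+G\sigma_x\le\pi,$$
where $\pi$ is a measure of total variation at most $Ch$. Testing with $P$ gives
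$$\iint PG\sigma_x\le Ch+\iint H(P_t+\sigma P_x).$$

By (16),
$$(P_t+\sigma P_x)(y)=\int k''(y-x)[\sigma]\,p(x)\,dx+k''*\hat e+k'*\mu .$$
The last two terms contribute at most $Ch$, because $\int|H|\,dx\le Ch$. By Cauchy–Schwarz and $H^2\le p/h$, the first contributes at most
$$\frac2h\,\mathcal J^{1/2}\Big(\frac1h\iiint k'(y-x)p(x)\Big)^{1/2}\le\frac Ch\sqrt{T\mathcal J}.$$

Combining this with (17) and (18) gives $\mathcal J\le C(h+T/h^2)\le Ch$. This proves (15), Proposition 4 and Theorem 1. ∎

## 6. Proof of Theorem 2

In the example, weak waves of one family make a viscous layer widen and narrow repeatedly. The layer then emits waves of another family, which the inviscid solution lacks. Notation in this section is independent of the previous ones.

Consider
$$\begin{aligned}a_t-a_x&=\varepsilon a_{xx},& b_t+\big(\tfrac12a(b^2-d^2)\big)_x&=\varepsilon b_{xx},\\ c_t+(c+b^2-d^2)_x&=\varepsilon c_{xx},& d_t+2d_x&=\varepsilon d_{xx}.\end{aligned}$$
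The eigenvalues are $-1,\ ab,\ 1,\ 2$. We take $\varepsilon=1$ and rescale at the end.

**An oscillating profile.** Let $\alpha$ be smooth and $2L$-periodic, equal to $1$ on $[1,L]$ and to $2$ on $[L+1,2L]$, and monotone in between. Solve
$$B_\tau+\alpha(\tau)BB_y=B_{yy},\qquad B(0,y)=-\mathrm{sgn}\,y.$$
The solution is odd and nonincreasing in $y$. Comparison on $y>0$ gives $-1\le B\le-\tanh(y/2)$ there. In particular, $M(\tau)=\int(1-B^2)\,dy$ lies in $[0,4]$.

For constant $\alpha$, the Hopf–Cole formula shows that the solutions starting from $-\mathrm{sgn}\,y$ and $-\tanh(y/2)$ converge in $L^1$ to $-\tanh(\alpha y/2)$. For this profile $M=4/\alpha$. By comparison there is $L_0$, independent of $L$, such that, modulo $2L$,
$$M\ge7/2\ \text{ on }[L_0,L],\qquad M\le5/2\ \text{ on }[L+L_0,2L].$$
Fix $L$ large. Then over each period
$$\int M(\tau)\sin(\pi\tau/L)\,d\tau\ge2L/\pi-7L_0\ge L/2. \tag{19}$$

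**The data.** Let $0<\kappa\le\delta^2$ and let $n$ be a large integer. Put $r=n/\kappa$ and $T=2Lnr^2=2L\kappa r^3$. Take
$$\bar a(x)=\frac{\alpha(x/r^2)}{\delta r}\ \text{ on }[0,T],\qquad\bar a=\frac2{\delta r}\ \text{ elsewhere},$$
$$\bar b=-\delta\,\mathrm{sgn}\,x,\qquad\bar c=0,\qquad\bar d=\delta.$$
The total variation is at most $2\kappa/\delta+2\delta\le4\delta$.

In the inviscid limit, $d=\delta$ and $a$ is smooth and positive. The limit of $b$ is therefore the Kruzhkov solution, which is the stationary shock $\bar b$. Hence $b^2=d^2$, and the inviscid solution has $c\equiv0$.

**The viscous solution.** Constants $C$ now depend on $\delta$ and $L$, but not on $\kappa$ or $n$. The heat kernel gives
$$|a_x|\le Cr^{-3},\qquad|a(t,x)-\bar a(t)|\le C(r^{-2}+|x|r^{-3})\qquad(t\le T).$$
The function $b_0=\delta B(t/r^2,x/r)$ solves the $b$-equation with $\bar a(t)$ in place of $a(t,x)$. By the bounds on $B$,
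$$\int(\delta^2-b_0^2)\,dx+\int|x||b_{0,x}|\,dx\le Cr.$$
So the residual of $b_0$ in the true equation has $L^1$ norm at most $Cr^{-2}$. Scalar $L^1$ contraction gives
$$\|b(t)-b_0(t)\|_{L^1}\le CTr^{-2}\le C\kappa r\qquad(t\le T).$$
Also $|b|\le\delta$ by the maximum principle.

Put $g=\delta^2-b^2$ and $g_0=\delta^2-b_0^2$. Then $c_t+c_x-c_{xx}=g_x$. Test this equation with the adjoint solution
$$\varphi=\exp\big(-\nu^2(T-t)+i\nu(t-x)\big),\qquad\nu=\frac{\pi}{Lr^2}.$$
This gives
$$\|c(T)\|_{L^1}\ge\nu\Big|\int_0^T\!\!\int g\varphi\,dx\,dt\Big|.$$

Replacing $g$ by $g_0$ changes the double integral by at most $C\kappa rT$. Then replacing $\varphi$ by $e^{i\nu t}$ changes it by at most
$$\int_0^T\!\!\int g_0(\nu|x|+\nu^2T)\,dx\,dt\le CT.$$
By (19), the imaginary part of what remains is at least $\delta^2rT/4$. Therefore
$$\|c(T)\|_{L^1}\ge\nu rT\big(\delta^2/4-C\kappa-C/r\big).$$

Fix $\kappa$ small. For large $n$, the right side is at least $c_0T^{2/3}$. Rescaling $t$ and $x$ by $\varepsilon_n=1/T$ gives an error at time $1$ of at least $c_0\varepsilon_n^{1/3}$. ∎
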